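\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}\newcommand{\bP}{{\bf P}}\newcommand{\x}{{\bf x}}
\newcommand{\sS}{\mathsf S}\newcommand{\sT}{\mathsf T}\newcommand{\sF}{\mathsf F}
\newcommand{\sg}{\mathsf g}\newcommand{\sh}{\mathsf h}\newcommand{\pp}{\mathsf p}
\newcommand{\oT}{\overline T}\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
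\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\pos}{pos}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Area}{Area}

\begin{document}
\title{The tropical vertex in the elliptic Hall algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Commutators in the tropical vertex group are known to compute genus 0 Gromov-Witten invariants of blown-up toric surfaces, and their quantizations compute invariants of all genera. We prove a formula for a two-parameter commutator which specializes to both. Commutators in the elliptic Hall algebra are equivalent to counts of 1-dimensional sheaves on the same surfaces over finite fields, weighted by their cohomology. The formula holds in all curve classes and for all positions of the blown-up points. The proof is a trace calculation in affine Hecke algebras.
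\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Commutators}
For $m=(a,b)\in\ZZ^2$, write $\x^m=x^ay^b$. A primitive vector $m$ and a formal series $f$ in $\x^m$ with constant term 1 define an automorphism
$$\theta_{m,f}(\x^{m'})=f^{\det(m,m')}\,\x^{m'}.$$
Such automorphisms generate the tropical vertex group. Let
$$S=\theta_{(1,0),\,(1+s_1x)\cdots(1+s_{\ell_1}x)},\qquad T=\theta_{(0,1),\,(1+t_1y)\cdots(1+t_{\ell_2}y)}.$$
The commutator $T^{-1}STS^{-1}$ is a slope ordered product of elements $\theta_{(a,b),f_{(a,b)}}$, one for each primitive vector with $a,b>0$.

Gross, Pandharipande and Siebert found the meaning of the factors. Take the toric surface whose fan consists only of the rays through $(-1,0)$, $(0,-1)$, $(a,b)$, with divisors $D_1,D_2,D_\out$. Blow up $\ell_1$ distinct points of $D_1$ and $\ell_2$ distinct points of $D_2$. Let $\bP=(\bP_a,\bP_b)\in\NN^{\ell_1}\times\NN^{\ell_2}$ have sizes $ak$ and $bk$. Let $\beta$ be the class of complete curves of degrees $\bP$ on the exceptional divisors, degree $k$ on $D_\out$, and degree 0 on the strict transforms of $D_1,D_2$. By \cite[Theorems 0.1 and 5.4]{GPS},
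\begin{equation}\label{gps}
\log f_{(a,b)}=\sum_{k,\bP}k\,N[\bP]\,s^{\bP_a}t^{\bP_b}(x^ay^b)^k,
\end{equation}
where $N[\bP]$ is the genus 0 Gromov-Witten invariant of class $\beta$ with maximal tangency to $D_\out$. Bousseau \cite{Bo}, using \cite{FS}, proved a one-parameter deformation of \eqref{gps}. It computes the genus $g$ invariants $N^g[\bP]$ with insertion $(-1)^g\lambda_g$. Our purpose is to add a second parameter.

\subsection{Elliptic Hall algebra}
Let $q_1q_2q_3=1$ and $\kappa_k=(q_1^k-1)(q_2^k-1)(q_3^k-1)$. The elliptic Hall algebra $\cE$ of Burban and Schiffmann \cite{BS} has generators $u_m$ for $0\ne m\in\ZZ^2$. For primitive $m$, put
$$1+\kappa_1\sum_{k\ge1}\vartheta_{km}s^k=\exp\sum_{k\ge1}\frac{\kappa_k}{k}u_{km}s^k,\qquad
\sT_m(s)=\exp\sum_{k\ge1}\frac{(-1)^{k-1}}{k}u_{km}s^k.$$
The relations say that generators with collinear indices commute, and that
\begin{equation}\label{rel}
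[u_{m'},u_m]=\vartheta_{m+m'}
\end{equation}
if $\det(m,m')>0$, one of $m,m'$ is primitive, and the triangle $0,m,m+m'$ has no interior lattice point. The relations are invariant under $\SL_2(\ZZ)$ and symmetric in $q_1,q_2,q_3$.

We lift $S$ and $T$ to $\sS=\prod_i\sT_{(1,0)}(s_i)$ and $\sT=\prod_j\sT_{(0,1)}(t_j)$. The commutator $\sS^{-1}\sT\sS\sT^{-1}$ has a unique expansion in monomials in the $u_m$ ordered by increasing slope. Keep the monomials which involve only multiples of $(a,b)$, and call their sum
$$\sF_{(a,b)}=1+\sum_{k,\bP}\sF[\bP]\,s^{\bP_a}t^{\bP_b}.$$
Let $c[\bP](q_1,q_2,q_3)$ be the coefficient of $u_{k(a,b)}$ in $\sF[\bP]$.

\subsection{Sheaves}
Now construct the same blow-up over $\FF_q$, at any distinct rational points. Consider all pure 1-dimensional sheaves $\cF$ with proper support of class $\beta$. There is no stability condition, and the support may be reducible or nonreduced. For a partition $\nu$ of $k$, let $n_\nu(\cF)$ be the number of filtrations of $\cF|_{D_\out}$ by subsheaves with successive quotients of dimensions $\nu_1,\nu_2,\ldots$ over $\FF_q$. Define
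$$Z_\nu[\bP]=\sum_{\cF}\frac{n_\nu(\cF)}{|\Aut\cF|}\;q_1^{h^1(\cF)}q_2^{h^0(\cF)}.$$
We will see that $Z_\nu[\bP]$ is a rational function of $q_1,q_2$ which can be restricted to the curve $q_1q_2=q$.

Write the monomial symmetric function of $\nu$ in terms of the power sums $\pp_j$, and let $\mathsf m_\nu\in\cE$ be its value at $\pp_j=-(1-q_1^j)(1-q_2^j)\,u_{j(a,b)}$. The self-intersection $\beta^2$ is $abk^2$ minus the sum of the squares of the parts of $\bP$.

\subsection{Formula}
\begin{theorem}\label{main}
{\rm(i)} For every prime power $q$, we have on the curve $q_1q_2=q$
$$\sF[\bP]=q^{-(\beta^2+k)/2}\sum_{\nu\vdash k}Z_\nu[\bP]\,\mathsf m_\nu .$$
{\rm(ii)} The coefficients of $\sF_{(a,b)}$ are symmetric in $q_1,q_2,q_3$ and regular at $(1,1,1)$. The substitution $q_i=1$, $u_m=\x^m$ turns $\sF_{(a,b)}$ into $f_{(a,b)}$. Moreover,
\begin{equation}\label{spec}
c[\bP](1,1,1)=kN[\bP],\qquad
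c[\bP](e^{i\hbar},e^{-i\hbar},1)=2\sin\Big(\frac{k\hbar}2\Big)\sum_{g\ge0}N^g[\bP]\,\hbar^{2g-1}.
\end{equation}
\end{theorem}

The curves $q_1q_2=q$ are Zariski dense, so (i) determines $\sF[\bP]$. For $k=1$ the formula is especially simple. The curves of class $\beta$ are then integral, of arithmetic genus $g=(\beta^2+1)/2$. Let $\mathcal C^{[n]}$ parameterize such a curve together with a subscheme of length $n$.

\begin{theorem}\label{hilb}
If $k=1$, then $c[\bP]$ is a virtual character of $\SL_3$, and
$$\sum_{n\ge0}|\mathcal C^{[n]}(\FF_q)|\,z^n=\frac{(qz)^g\;c[\bP](z^{-1},qz,q^{-1})}{(1-z)(1-qz)}.$$
\end{theorem}

So $N[\bP]$ is the dimension of a virtual representation whose character is a sum of zeta functions of curves. By the symmetry, Euler characteristics of Hilbert schemes ($q=1$) and point counts of compactified Jacobians ($z=1$) both recover the higher genus series in \eqref{spec}.

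We prove more general statements. Theorem \ref{full} allows any number of generators with directions in a half-plane, and it also determines the coefficients of the monomials of mixed slope. Theorem \ref{bps} counts sheaves for blow-ups in arbitrary directions, where the answer depends on the positions of the points.

The equalities \eqref{spec} use the theorems of \cite{GPS,Bo}, which we do not reprove. We have no Gromov-Witten interpretation of the second parameter. The extension of \eqref{gps} to higher dimensions in \cite{AG} goes in a different direction.

For $\ell_1=\ell_2=1$, the commutator is the subject of the five-term relation of Garsia and Mellit \cite{GM}; see also \cite{Zen}. Refining curve counts by relative Hilbert schemes was proposed by G\"ottsche and Shende \cite{GS} and pursued in \cite{NPS}. A symmetry of three parameters is in the spirit of the conjectures of \cite{NO}. Other links between Hecke algebras and $\cE$ appear in \cite{GZ,GN,KT}. Our counts are modelled on those for character varieties and parabolic bundles in \cite{HLV,Me}, and inserting the number of sections into a trace is the idea of Jacquet and Zagier \cite{JZ}.

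\subsection{Plan of the paper}
Section \ref{s1} recalls the pairing on $\cE$ and proves Theorem \ref{main}(ii). The main step is in Section \ref{s2}, where the pairing is identified with a weighted trace on affine Hecke algebras. In Section \ref{s3}, counts of sheaves are converted into such traces. The commutator formulas follow in Section \ref{s4}. Integral curves and examples are treated in Section \ref{s5}.

\section{The elliptic Hall algebra}\label{s1}

\subsection{Pairing}
We work over $\KK=\QQ(q_1,v)$ with $q=q_1q_2=v^2$. Put $\eta_j=v^j-v^{-j}$ and $\eta=\eta_1$. Then
\begin{equation}\label{eta}
\frac{\eta_j}{\kappa_j}=\frac{-v^j}{(1-q_1^j)(1-q_2^j)},\qquad
\frac{\eta_j^2}{\kappa_j}=\sum_{n\ge0}q_2^{jn}+\sum_{n>0}q_1^{jn}.
\end{equation}
The vector $(a,b)$ has \emph{height} $a$ and \emph{slope} $b/a$. Let $\cE^+$ be generated by the $u_m$ of positive height. For $m$ primitive, let $\Lambda_m=\KK[u_m,u_{2m},\ldots]$. For $d\in\ZZ^r$, define the \emph{word} $e_d=u_{(1,d_1)}\cdots u_{(1,d_r)}$. Let
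$$\sg(x)=\exp\sum_{j\ge1}\frac{\kappa_j}jx^j=\prod_{n=1}^3\frac{1-x/q_n}{1-q_nx},\qquad
\sg_\sigma=\prod_{i<j,\ \sigma(i)>\sigma(j)}\sg(x_i/x_j)\quad(\sigma\in S_r).$$
We use the following facts from \cite[Sections 4--5]{BS} and \cite[Sections 3--4 and Proposition 5.7]{Ne}.
\begin{enumerate}
\item[(E1)] The words span $\cE^+$. The monomials in the $u_m$ ordered by increasing slope form a basis.
\item[(E2)] There is a symmetric pairing on $\cE^+$ for which this basis is orthogonal. For primitive $m_i$, the ordered monomial $\prod_iu_{k_im_i}$ has norm $\prod_ik_i/\kappa_{k_i}$ times the number of permutations of equal factors.
\item[(E3)] The pairing $(e_d,e_{d'})$ is the coefficient of $x^d$ in
$$\kappa_1^{-r}\sum_{\sigma\in S_r}x_1^{d'_{\sigma(1)}}\cdots x_r^{d'_{\sigma(r)}}\,\sg_\sigma .$$
\end{enumerate}
Formula (E3) is the expansion of the Hopf pairing for the coproduct $u_{(1,d)}\mapsto u_{(1,d)}\otimes1+1\otimes u_{(1,d)}+\kappa_1\sum_{n>0}\vartheta_{(0,n)}\otimes u_{(1,d-n)}$.

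\begin{lemma}\label{torus}
Let $\zeta^2\in\{q_1,q_2,q_3\}$. There is a homomorphism $\psi_\zeta$ from $\cE^+$ to the quantum torus $\x^{m'}\x^m=\zeta^{\det(m,m')}\x^{m+m'}$ with $\psi_\zeta(u_{km})=\x^{km}/(\zeta^k-\zeta^{-k})$ for $m$ primitive.
\end{lemma}
\begin{proof}
This is well known. A triangle in \eqref{rel} has sides of lattice lengths $1,1,k$, where $k=\det(m,m')$. If $m+m'$ is primitive, the relation is clearly preserved. Otherwise, say for $\zeta^2=q_1$, it follows from
$$\exp\sum_j\frac{\kappa_js^j}{j(\zeta^j-\zeta^{-j})}=\frac{(1-\zeta q_2s)(1-\zeta q_3s)}{(1-\zeta s)(1-s/\zeta)}=1+\kappa_1\sum_{k\ge1}\frac{\zeta^k-\zeta^{-k}}{(\zeta-\zeta^{-1})^2}s^k.\qedhere$$
\end{proof}

\subsection{Specialization}
The Laurent polynomial $\kappa_j/\kappa_1$ equals $j^3$ at $(1,1,1)$. Let $R$ be the ring $\QQ[q_1^{\pm1},q_2^{\pm1}]$ with all these polynomials inverted. The next result is essentially known \cite{MS}. We prove the form which we need.

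\begin{proposition}\label{limit}
The $R$-span of the ordered monomials is a subalgebra of $\cE^+$. At $(q_1,q_2,q_3)=(\zeta^2,\zeta^{-2},1)$, with $\zeta$ an indeterminate or $1$, it becomes the enveloping algebra of the Lie algebra
$$[U_{m'},U_m]=[\det(m,m')]\,U_{m+m'}.$$
Here $[k]=(\zeta^k-\zeta^{-k})/(\zeta-\zeta^{-1})$, and $U_{km}=[k]u_{km}$ for $m$ primitive.
\end{proposition}
\begin{proof}
Let $L$ be the $R$-span of the iterated commutators of the $u_{(1,d)}$, and let $\widehat L=\sum_{j\ge1}\kappa_1^{j-1}L^j$. Then $\widehat L$ is closed under commutators and $\kappa_1\widehat L^2\subseteq\widehat L$. Every vector of height at least 2 is a sum $m+m'$ as in \eqref{rel} with both heights positive. By induction on the height, all $u_m$ lie in $\widehat L$.

For $A$ of height $r$, put $\widehat A=\kappa_1^r\sum_d(e_d,A)x^d$. By (E3),
$$\widehat{AB}=\sum_{I\sqcup J}\widehat A(x_I)\widehat B(x_J)\prod_{i\in J,\ j\in I,\ i<j}\sg(x_i/x_j).$$
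As $\sg\equiv1$ modulo $\kappa_1$, each commutator gains a factor $\kappa_1$. So $(e_d,L^j)\subseteq\kappa_1^{-j}R$, and words pair with a monomial with $l$ factors into $\kappa_1^{-l}R$. If the monomial is ordered, its norm is $\kappa_1^{-l}$ times a unit. Hence the words and the ordered monomials have the same $R$-span.

Elements of $\widehat L$ pair with this span into $\kappa_1^{-1}R$. The coefficient in $[u_{m'},u_m]$ of an ordered monomial with $l$ factors is therefore divisible by $\kappa_1^{l-1}$. So the $u_m$ span a Lie algebra at $q_3=1$. Its structure constants are read off from $\psi_\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(ii)}]
Move the first quadrant into the open right half-plane by $\SL_2(\ZZ)$. The symmetry is that of the relations, and the regularity follows from Proposition \ref{limit}. At $q_3=1$, the commutator lies in the group of a pronilpotent Lie algebra. It is therefore an ordered product of exponentials, one for each slope. Expanding the product shows that the factors are the $\sF_{(a,b)}$. So $\log\sF_{(a,b)}=\sum c[\bP]s^{\bP_a}t^{\bP_b}u_{k(a,b)}$ at $q_3=1$.

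For $\zeta=1$, send $U_m$ to the derivation $\x^{m'}\mapsto\det(m,m')\x^{m+m'}$. This antihomomorphism takes $\exp\sum c_ku_{km}$ to $\theta_{m,f}$ with $\log f=\sum c_k\x^{km}$. It takes our commutator to $T^{-1}STS^{-1}$. Thus $\sF_{(a,b)}$ specializes to $f_{(a,b)}$, and \eqref{gps} gives the first equality in \eqref{spec}.

For $\zeta=e^{i\hbar/2}$, the elements $\psi_\zeta(\sT_m(s))$ are quantum dilogarithms. The main theorem of \cite{Bo} states that the factor of direction $m$ in the resulting commutator has logarithm $-i\sum N^g[\bP]\hbar^{2g-1}s^{\bP_a}t^{\bP_b}\x^{km}$. This gives the second equality.
\end{proof}

\section{Traces on affine Hecke algebras}\label{s2}

\subsection{Definitions}
Let $W=W_r$ be the group of bijections $w$ of $\ZZ$ with $w(i+r)=w(i)+r$. It is generated by the shift $\pi(i)=i+1$ and the periodic transpositions $s_i$ of $i$ and $i+1$. Each element is uniquely $t_\lambda\sigma$, where $\sigma\in S_r$ and $t_\lambda(i)=i+r\lambda_i$ for $1\le i\le r$. Its degree is $\sum\lambda_i$. The length $\ell(w)$ counts inversions up to translation by $r$.

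The affine Hecke algebra $H=H_r$ has a basis $T_w$, with $T_wT_{w'}=T_{ww'}$ when lengths add, and $T_i-T_i^{-1}=\eta$ for $T_i=T_{s_i}$. We write $\pi$ for $T_\pi$. A second basis is $\oT_w=(T_{w^{-1}})^{-1}$. The Bernstein elements, defined by
$$X_1=\pi T_{r-1}\cdots T_1,\qquad X_i=T_iX_{i+1}T_i,$$
generate a Laurent polynomial ring $\cA$, and $H=\bigoplus_{\sigma\in S_r}\cA T_\sigma$. For $f\in\cA$, we have $T_\sigma f=\sigma(f)T_\sigma$ up to terms with shorter permutations. Polynomials symmetric in $X_i,X_{i+1}$ commute with $T_i$, and symmetric polynomials are central. Concatenating the generators $X_i,T_i$ embeds $H_r\otimes H_{r'}$ in $H_{r+r'}$. The involution $w^\vee(i)=1-w(1-i)$ induces an automorphism of $H$ with $X_i^\vee=X_{r+1-i}^{-1}$.

For the moment, let $q_1,q_2,v$ be independent. Put
$$h^0(w)=|\{i:i\le0<w(i)\}|,\qquad h^1(w)=|\{i:w(i)\le0<i\}|,\qquad\wt(w)=q_1^{h^1(w)}q_2^{h^0(w)}.$$
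For $w=t_\lambda\sigma$, we have $h^0=\sum\max(\lambda_i,0)$ and $h^1=\sum\max(-\lambda_i,0)$. So the operator $E(\oT_w)=\wt(w)\oT_w$ commutes with multiplication by $T_1,\ldots,T_{r-1}$ on either side. Define
$$\Psi(h,h')=\Tr\big(A\mapsto h\,E(A)\,h'^\vee\big)=\sum_w\wt(w)\tr(\oT_{w^{-1}}h\oT_wh'^\vee).$$
Here $\tr$ is the trace on $H$ with $\tr(\oT_w\oT_{w'})=\delta_{ww',1}$. Modulo any power of $(q_1,q_2)$, the operator $E$ has finite rank.

\begin{lemma}\label{rational}
The form $\Psi$ is symmetric. Its values are rational functions whose denominators are products of factors $1-q_1^iq_2^j$ with $0\neq(i,j)\in\NN^2$.
\end{lemma}
\begin{proof}
For the symmetry, apply $\vee$ inside $\tr$ and use $\wt((w^\vee)^{-1})=\wt(w)$. Next, fix $h,h'$ and compute the coefficient of $\oT_w$ in $h\oT_wh'^\vee$ one generator at a time. For $w=t_\lambda\sigma$, the result depends only on $\sigma$ and on finitely many comparisons of the differences $\lambda_i-\lambda_j$ with constants. So $\Psi$ is a finite combination of generating series of lattice points in rational polyhedra.
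\end{proof}

We can therefore impose $q_1q_2=v^2$ and regard $\Psi$ as a $\KK$-bilinear form. If we write $q_1=\epsilon v$ and $q_2=v/\epsilon$, the defining sum still converges in $\QQ(\epsilon)((v))$, because its coefficients take finitely many values.

\subsection{Alcove walks}
For $d,d'\in\QQ^r$, write $d\ge d'$ if $d-d'$ has sum 0 and nonnegative partial sums. The group $W$ acts affinely on $\QQ^r$, and $\delta(w)=-\frac1r(w^{-1}(1),\ldots,w^{-1}(r))$ is an interior point of the alcove of $w$. We have $\delta(t_\lambda w)=\delta(w)+\lambda$ and $\delta(w\pi)=\delta(w)+\frac1r(1,\ldots,1)$.

Call the step from $w$ to $ws_i$ \emph{upward} if $\delta(ws_i)>\delta(w)$. Equivalently, the residue of $w(i)$ in $\{1,\ldots,r\}$ exceeds that of $w(i+1)$. The alcove walk basis $N_{t_\lambda\sigma}=X^\lambda\oT_\sigma$ satisfies (see \cite{Ra})
\begin{equation}\label{walk}
N_{t_\lambda w}=X^\lambda N_w,\qquad N_{w\pi}=N_w\pi,\qquad N_{ws_i}=N_wT_i\ \text{ for an upward step}.
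\end{equation}

For $m=(a,b)$ primitive with $a>0$, define
$$\gamma(k,m)=\pi^{bk}\varepsilon\in H_{ak}.$$
Here $\varepsilon$ is the symmetrizing idempotent of $J=(S_k)^a$, so $T_i\varepsilon=v\varepsilon$ for $s_i\in J$. It commutes with $\pi^k$ and is fixed by $\vee$.

\begin{lemma}\label{support}
{\rm(i)} For each $h'$, there is a finite set of $d'$ such that $\Psi(X^d,h')=0$ unless $d\ge d'$ for one of them. For $h'=1$, we can take $d'=0$.

{\rm(ii)} $\Psi(X^d,\gamma(k,m))=0$ unless $d\ge\frac ba(1,\ldots,1)$.
\end{lemma}
\begin{proof}
We may keep $q_1,q_2,v$ independent, so that traces can be computed in any basis. Let $\delta_J(w)$ be the average of $\delta$ over $wJ$, a point of the closed alcove of $w$. Write $w'\prec w$ if $\delta(w')<\delta(w)$ and $\delta_J(w')\le\delta_J(w)$.

Expand $\oT_w$ along a reduced word, using \eqref{walk} and $T_i^{-1}=T_i-\eta$. We obtain $N_w$, plus multiples of $N_{w'}$ for the endpoints $w'$ of walks which omit some steps that would have been upward. Restore the last omitted step. From there on the walk is a minimal gallery, so it ends above the wall crossed by that step. The alcove of $w'$ is the reflection of the new endpoint in this wall, hence is lower for $\prec$. By induction on the number of omissions, $w'\prec w$. Also $\ell(w')<\ell(w)$, so the inverse change of basis is triangular as well. Thus
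$$E(N_w)\in\wt(w)N_w+\operatorname{span}\{N_{w'}:w'\prec w\}.$$

Left multiplication by $X^d$ adds $d$ to $\delta$. Right multiplication by $h'^\vee$ changes $\delta$ by one of finitely many vectors. Looking at diagonal entries gives (i). For (ii), compute the trace on $H\varepsilon$ in the basis $N_w\varepsilon$, $w\in W/J$. Right multiplication by $\gamma(k,m)^\vee=\pi^{-bk}\varepsilon$ subtracts $\frac ba(1,\ldots,1)$ from $\delta_J$, and (ii) follows in the same way.
\end{proof}

\subsection{Relations}
For $1\le i<r$, abbreviate $X=X_i$, $X'=X_{i+1}$, $T=T_i$. Let $\equiv$ denote congruence modulo the span, for all $i$, of the elements
\begin{align}
&Th-hT,&&h\in H,\label{R1}\\
&q\,XhX'+X'hX-q_1XX'h-q_2\,hXX',&&h\in H\cdot(T+v^{-1}).\label{R2}
\end{align}

\begin{proposition}\label{kill}
If $h\equiv0$, then $\Psi(h,h')=0$ for all $h'$.
\end{proposition}
\begin{proof}
Put $\Phi=\Psi(\,\cdot\,,h')$. It kills \eqref{R1} because $E$ commutes with $T$. For $0\le j\le r$, define $\Phi_j$ in the same way with $E$ replaced by $E_j=q_1^{-j}\pi^jE\pi^{-j}$. By \eqref{walk}, $\pi^j=X_1\cdots X_j\oT_\sigma$ for some $\sigma\in S_r$. Hence
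\begin{equation}\label{phij}
\Phi_j(h)=q_1^{-j}\,\Phi\big((X_1\cdots X_j)^{-1}h\,X_1\cdots X_j\big).
\end{equation}
Since $q_1q_2=q$, the eigenvalue of $E_j$ on $\oT_w$ is $q_1^{-\deg w}q^{n_j(w)}$, where $n_j(w)=|\{n\le0:w(n)>j\}|$.

Suppose $\ell(w)<\ell(s_iw)$, that is, $w^{-1}(i)<w^{-1}(i+1)$. Then
$$q\cdot q^{n_i(w)}+q^{n_i(s_iw)}=q^{n_{i-1}(w)}+q\cdot q^{n_{i+1}(w)}.$$
Indeed, after division by $q^{n_{i+1}(w)}$, both sides are $q+1$, $2q$ or $q^2+q$ according as none, one or both of $w^{-1}(i),w^{-1}(i+1)$ are $\le0$. On the span of $\oT_w$ and $\oT_{s_iw}$, the operators $E_{i\pm1}$ are scalars, while $C=T+v^{-1}$ satisfies $C\oT_w=v\oT_w+\oT_{s_iw}=vC\oT_{s_iw}$. Therefore $vCE_iC=C(E_{i-1}+qE_{i+1})$. Taking traces,
$$\Phi_i\big((vT+1)h\big)=\Phi_{i-1}(h)+q\,\Phi_{i+1}(h)\qquad(h\in HC).$$
Insert \eqref{phij}, conjugate $h$ by $X_1\cdots X_{i-1}$, and replace $h$ by $XX'h$. The result is
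$$\Phi\big(X'(vT+1)hX\big)=q_1\Phi(XX'h)+q_2\Phi(hXX').$$
Finally $X'T=T^{-1}X$, $XT^{-1}=TX'$ and $hT=vh$. So $\Phi(X'ThX)=\Phi(XhXT^{-1})=v\Phi(XhX')$, and $\Phi$ kills \eqref{R2}.
\end{proof}

\begin{lemma}\label{span}
Every element of $H$ is congruent to an element of $\cA$.
\end{lemma}
\begin{proof}
Let $I_\sigma\subseteq\cA$ be the ideal of those $f$ for which all elements of $\cA fT_\sigma$ are congruent to elements of $\cA$. We prove $I_\sigma=\cA$ by induction on $\ell(\sigma)$, and may discard terms with shorter permutations. Let $\sigma\ne1$.

If $s$ is a simple reflection with $\ell(s\sigma)<\ell(\sigma)$, then \eqref{R1} gives $fT_\sigma\equiv s(f)T_{s\sigma}T_s$. So we are done if $\ell(s\sigma s)<\ell(\sigma)$, and $I_{s\sigma s}=s(I_\sigma)$ otherwise. By \cite[Theorems 3.2.9 and 3.1.4]{GP}, these moves and their inverses reduce us to $\sigma=s_js_{j+1}\cdots s_i\,\sigma'$. Here $\sigma'$ fixes the set $B=\{j,\ldots,i+1\}$, which is thus a cycle of $\sigma$. The moves for $s_j,\ldots,s_i$ in turn lead back to $\sigma$, so $I_\sigma$ is invariant under this cycle.

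Apply \eqref{R2} to $h=fT_{\sigma s_i}(T_i+v^{-1})$. The leading term shows
$$(X_{\sigma(i)}-q_1X_i)(X_{i+1}-q_2X_{\sigma(i+1)})\in I_\sigma .$$
Put $\rho_n=X_{\sigma(n)}/X_n$. Since $\sigma(i)=i+1$, the invariance gives $(\rho_n-q_1)(q_2\rho_{\sigma(n)}-1)\in I_\sigma$ for all $n\in B$. At a common zero, either all $\rho_n$ equal $q_1$, or all equal $q_2^{-1}$. Both contradict $\prod_{n\in B}\rho_n=1$. By the Nullstellensatz, $I_\sigma=\cA$.
\end{proof}

The third parameter appears in the next lemma.

\begin{lemma}\label{cubic}
There is a nonzero symmetric polynomial $Q(X,X')$ such that
$$f\,Q\cdot(X-q_1X')(X-q_2X')(X-q_3X')\equiv0$$
for all $f\in\cA$ symmetric in $X,X'$.
\end{lemma}
\begin{proof}
For such $f$, we have $Xf=TX'fT\equiv X'fT^2$. Thus
\begin{equation}\label{rk2}
\eta X'fT\equiv(X-X')f.
\end{equation}
For any $f_1\in\cA$, apply \eqref{R2} to $h=f_1(T+v^{-1})$, using $TX=X'T+\eta X$ and $TX'=XT-\eta X$. We find $f_1AT\equiv f_1B$, where
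$$A=(X'-q_1X)(X'-q_2X),\qquad B=q\eta X^2-\big(2v-(q_1+q_2)/v\big)XX'.$$
Let $A'=(X-q_1X')(X-q_2X')$ and take $f_1=\eta X'A'f$. As $AA'f$ is symmetric, \eqref{rk2} gives $fA'\big((X-X')A-\eta X'B\big)\equiv0$. Expanding, we have $(X-X')A-\eta X'B=(qX-X')\,Q$ with $Q=X^2+\big(1-q-(q_1+q_2)/q\big)XX'+X'^2$.
\end{proof}

\subsection{Equivalence}
\begin{theorem}\label{hecke}
There is a graded linear map $\Upsilon:\bigoplus_rH_r\to\cE^+$, constant on congruence classes, with
$$\Upsilon(X^d)=\eta^re_d,\qquad\Upsilon(h\otimes h')=\Upsilon(h)\Upsilon(h'),\qquad\Psi(h,h')=(\Upsilon(h),\Upsilon(h')).$$
\end{theorem}
\begin{proof}
We first show $\Psi(X^d,X^{d'})=\eta^{2r}(e_d,e_{d'})$. For $f\in\cA$, let $\Gamma(f)=\sum_d\Psi(X^d,f)x^d$. By Lemma \ref{support}(i), $\Gamma(f)$ lies in the integral domain
$$\mathbb D=\KK[[x_1/x_2,\ldots,x_{r-1}/x_r]][x_1^{\pm1},\ldots,x_r^{\pm1}].$$
A symmetric $p$ is central and $p(X)^\vee=p(X^{-1})$, so $\Gamma(pf)=p(x)\Gamma(f)$. By Galois theory, there are unique $G_\sigma$ in the fraction field of $\mathbb D$ with
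$$\Gamma(f)=\sum_{\sigma\in S_r}G_\sigma\cdot f|_{X_{\sigma(i)}=x_i}.$$
Suppose $\sigma(i)=n$ and $\sigma(j)=n+1$ with $i<j$. By symmetry of $\Psi$, Proposition \ref{kill} and Lemma \ref{cubic},
$$G_\sigma\prod_{l=1}^3(x_i-q_lx_j)+G_{s_n\sigma}\prod_{l=1}^3(x_j-q_lx_i)=0.$$
This says $G_{s_n\sigma}=\sg(x_i/x_j)G_\sigma$. Hence $G_\sigma=G\sg_\sigma$, where $G=\Gamma(1)/\sum_\sigma\sg_\sigma$.

By \eqref{eta}, $\Psi(1,1)=\sum_w\wt(w)=r!(\eta^2/\kappa_1)^r$. So $G$ is a power series in the $x_i/x_{i+1}$ with constant term $(\eta^2/\kappa_1)^r$. Let $\lambda>0$. Choose $d'$ increasing, with gaps large compared to $\lambda$, and put $d=d'+\lambda$. Only $\sigma=1$ contributes to the coefficient of $x^d$ in $\Gamma(X^{d'})$, so $\Psi(X^d,X^{d'})$ is the coefficient of $x^\lambda$ in $G$. On the other hand, every permutation of $d$ is $\ge d>d'$, so $x^{d'}$ does not occur in $\Gamma(X^d)$. Since $\Psi$ is symmetric, $G$ is constant. The claim now follows from (E3).

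By Lemma \ref{span}, we may write $h\equiv\sum c_dX^d$. Put $\Upsilon(h)=\eta^r\sum c_de_d$. This is well defined by Proposition \ref{kill}, because the pairing is nondegenerate and the words span. Finally, if $h$ or $h'$ is of the form \eqref{R1} or \eqref{R2}, then so is $h\otimes h'$. Hence $\Upsilon$ is multiplicative.
\end{proof}

\section{From sheaves to traces}\label{s3}

\subsection{Boundary conditions}
In this section $q$ is a prime power, $v=\sqrt q$, and $q_1,q_2$ are independent. Let $X^o$ be a toric surface over $\FF_q$ whose fan consists only of rays. On the divisor $D=D_m$ of a primitive vector $m=(a,b)$, the functions $x,y$ have orders $a,b$, and $\xi_D=y^ax^{-b}$ is a coordinate.

A \emph{sheaf} will be pure of dimension 1 with proper support. The action of $\xi_D$ on $\cF|_D$ is a conjugacy class in some $\GL_{k_D}(\FF_q)$. The vectors $k_Dm$ sum to zero, so they are the edges of a convex polygon $\Delta$. Fix the $k_D$ and class functions $\phi=(\phi_D)$, and let
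$$Z(\phi)=\sum_\cF\frac{q_1^{h^1(\cF)}q_2^{h^0(\cF)}}{|\Aut\cF|}\prod_D\phi_D(\cF|_D).$$
Using $\SL_2(\ZZ)$, we assume no ray is vertical. The \emph{right} rays are generated by vectors $m$ of positive height, and the \emph{left} rays by negatives $-m$ of such vectors.

\subsection{Paths}
A \emph{path} is a sequence of primitive vectors $m_j=(a_j,b_j)$, $1\le j\le l$, with positive heights and weakly decreasing slopes. On $I=\{1,\ldots,l\}\times\ZZ$, define $x(j,n)=(j,n+a_j)$ and $y(j,n)=(j,n+b_j)$. The slope of $(j,n)$ is that of $m_j$. Order $I$ lexicographically by the sequences
$$\big(\lfloor(n+tb_j)/a_j\rfloor\big)_{t\ge0},$$
breaking ties by $j$. Elements of equal slope are then ordered by $n$ and next by $j$. Identify $I$ with $\ZZ$ as an ordered set so that the elements with $0\le n<a_j$ become $1,\ldots,r$. Then $x$ is translation by $r$, and $y$ is an element $w\in W_r$, the \emph{permutation of the path}. It is an explicit fundamental alcove in the sense of \cite{GHKR}.

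\begin{lemma}\label{path}
{\rm(i)} We have $\ell(w^N)=N\ell(w)$ for $N\geq1$, and $w$ has $|\det(m_j,m_{j'})|$ inversions between $\{j\}\times\ZZ$ and $\{j'\}\times\ZZ$.

{\rm(ii)} Suppose the path is divided into consecutive groups, the $j$th consisting of $k_j$ copies of a vector $n_j$. Let $\varepsilon$ symmetrize the elements of $I$ with the same group and the same second coordinate. Then, for some $\sigma\in S_r$,
$$\oT_\sigma\,T_w\varepsilon\,\oT_\sigma^{-1}=\gamma(k_1,n_1)\otimes\gamma(k_2,n_2)\otimes\cdots.$$
\end{lemma}
\begin{proof}
We claim that if $i<i'$ and $w(i)>w(i')$, then $i$ has larger slope than $i'$. Applying $y$ deletes the first entry of a sequence. So the first entry for $i$ is strictly smaller than that for $i'$. If the slope of $i$ were not larger, all later entries for $i$ would be at most those for $i'$, and not all equal. This would give $w(i)<w(i')$.

By the claim, a pair changes order at most once under iteration of $w$. For $N$ divisible by all $a_j$, the translation $w^N$ has $N|\det(m_j,m_{j'})|$ inversions between the two sets. This proves (i).

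Let $\sigma$ sort $1,\ldots,r$ by group, preserving the order within each group. Then $\sigma w\sigma^{-1}$ is the element $(\pi^{b_1k_1},\pi^{b_2k_2},\ldots)$ of $\prod W_{a_jk_j}$, where now $n_j=(a_j,b_j)$. Walk from $\sigma$ to $\sigma w$ along a reduced word for $w$. By the claim, each step moves a value of an earlier group to the left of a value of a later group, so it is upward. Since $\sigma$ is shortest in its coset $(\prod S_{a_jk_j})\sigma$,
$$\oT_\sigma T_w=N_{\sigma w}=(\pi^{b_1k_1}\otimes\pi^{b_2k_2}\otimes\cdots)\,\oT_\sigma.$$
If $s_i$ occurs in $\varepsilon$, then $\sigma(i+1)=\sigma(i)+1$ and $\oT_\sigma T_i=T_{\sigma(i)}\oT_\sigma$. This proves (ii).
\end{proof}

\subsection{Lattice chains}
Let $V$ be a free $\FF_q[x^{\pm1}]$-module of finite rank. A \emph{chain at $0$} is a decreasing sequence of lattices $L^i\subset V\otimes\FF_q((x))$ with $L^{i+r}=xL^i$. A \emph{splitting} is a choice of complements $L^i=V_i\oplus L^{i+1}$ with $V_{i+r}=xV_i$. Write $\pos(L,L')=w$ if $L$ has a splitting $(V_i)$ for which $(V_{w(i)})$ splits $L'$. There are then canonical isomorphisms $\gr^iL'\cong\gr^{w(i)}L$. By the Bruhat decomposition, if $\ell(ww')=\ell(w)+\ell(w')$, then $\pos(L,L'')=ww'$ exactly when there is an $L'$ with $\pos(L,L')=w$ and $\pos(L',L'')=w'$, and this $L'$ is unique. Chains at $\infty$ are defined with $x^{-1}$ in place of $x$.

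Write each $k_D$ as an ordered sum of positive integers. A \emph{flagged sheaf} is a sheaf with filtrations of all $\cF|_D$ whose quotients have these dimensions. List each right ray $m$ once for every part of $k_D$. We obtain a path, with permutation $w$. The left rays $-m$ give in the same way a path with permutation $w'$.

\begin{lemma}\label{chains}
Flagged sheaves are equivalent to quadruples $(V,L,M,Y)$, where $L,M$ are chains at $0,\infty$ with steps of the given dimensions, $Y\in\Aut V$, and
$$\pos(L,YL)=w,\qquad\pos(M,Y^{-1}M)=w'.$$
The cohomology of the sheaf is that of the bundle on $\PP^1$ glued from $V,L^1,M^1$.
\end{lemma}
\begin{proof}
The morphism $x:X^o\to\PP^1$ has affine fibers, so $x_*\cF$ is a vector bundle with the same cohomology as $\cF$. Over the torus, $\cF$ is a module $V$ with an automorphism $Y$, the action of $y$. Properness of the support means that the valuations of the eigenvalues of $Y$ at 0 are slopes of right rays, and similarly for $Y^{-1}$ at $\infty$. We discuss only the point 0.

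Decompose $V\otimes\FF_q((x))=\bigoplus V(\mu)$ by these valuations. For $\mu=b/a$, an extension of the sheaf across $D=D_{(a,b)}$ is a lattice in $V(\mu)$ stable under all monomials regular along $D$. Multiply the lattice, and the preimages of the flag, by all powers of a monomial of order 1. We obtain a chain in $V(\mu)$ indexed by the elements of $I$ of slope $\mu$, which $x$ and $Y$ shift as $x$ and $y$ shift $I$. Conversely, such a chain gives an extension with a flag. Interleaving these chains by the order of $I$ gives a chain $L$ with $\pos(L,YL)=w$.

It remains to see that every $L$ with $\pos(L,YL)=w$ arises in this way. By Lemma \ref{path}(i), $\pos(Y^{-N}L,Y^NL)=w^{2N}$. By uniqueness of the intermediate chains, $L$ has a splitting such that $(V_{w^t(i)})$ splits $Y^tL$ for $|t|\le N$. The splittings of $L$ form a compact set, so one of them works for all $t$. Let $V'(\mu)$ be the $\FF_q((x))$-span of the $V_i$ of slope $\mu$. If $f$ has components $f_\mu\in V'(\mu)$, then the valuation of $Y^tf$ with respect to $L^1$ is $\min\{t\mu:f_\mu\ne0\}+O(1)$ for $t\in\ZZ$. Hence $V'(\mu)=V(\mu)$. So $L$ is split by the $V(\mu)$, and $Y$ shifts each summand as required.
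\end{proof}

\subsection{Cuspidal representations}
We view a representation of $\GL_k(\FF_q)$ as a functor on $k$-dimensional spaces. Parabolic induction $\rho\times\rho'$ is then a direct sum over subspaces $A$. Passing from $A$ to a complement exchanges the subspace and the quotient. Summing over all complements and dividing by $v^{kk'}$ defines $c:\rho\times\rho'\to\rho'\times\rho$.

Fix one representative $\rho$ of each class of irreducible cuspidal representations of the groups $\GL_d(\FF_q)$. Write $d=d(\rho)$, and let $\omega_\rho$ be the central character. For cuspidal $\rho,\rho'$, we have (see \cite{JS})
\begin{equation}\label{quad}
c^2=1\ \text{ if }\rho\ne\rho',\qquad c^2=1+\omega_\rho(-1)\,\eta_d\,c\ \text{ if }\rho=\rho'.
\end{equation}
Let us check the constants. The operator $c^2$ sums over complements $B$ of $A$ and $A'$ of $B$. The terms $A'=A$ give 1. By cuspidality, only complements $A'$ of $A$ contribute otherwise. Then $B$ is the graph of an isomorphism $g:A\to A'$. By Schur orthogonality, $\sum_g\rho(-g)\otimes\rho'(g^{-1})$ vanishes for $\rho\ne\rho'$. For $\rho=\rho'$, it is the flip times $\omega_\rho(-1)|\GL_d(\FF_q)|/\dim\rho=\omega_\rho(-1)v^{d^2}\eta_d$.

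We need Green's description of the characters \cite[Chapter IV]{Mac}, \cite{Zel}. Under parabolic induction, the class functions on all the groups $\GL_k(\FF_q)$ form a ring $\bigotimes_\rho\Lambda_\rho$, where each $\Lambda_\rho$ is a ring of symmetric functions. The complete symmetric function $\sh_k(\rho)$ is the character of the summand of $\rho^{\times k}$ on which each $\omega_\rho(-1)c_i$ acts by $v^d$. The irreducible characters of $\GL_p(\FF_q)$ are the products $\chi=\prod_\rho s_{\lambda(\rho)}$ of Schur functions with $\sum d(\rho)|\lambda(\rho)|=p$. The central character of $\chi$ is $\prod\omega_\rho^{|\lambda(\rho)|}$, and
\begin{equation}\label{green}
\frac{\chi(1)}{|\GL_p(\FF_q)|}=v^{p-p^2}\prod_\rho s_{\lambda(\rho)'}\big(q^{-d(\rho)},q^{-2d(\rho)},\ldots\big).
\end{equation}

Suppose each $\phi_D$ is a product of factors $\sh_k(\rho)$. Let $\gamma_\rho$ be the tensor product, by decreasing slope, of the $\gamma(k,m)$ over all factors $\sh_k(\rho)$ on right rays $m$. Define $\gamma'_\rho$ likewise from the left rays $-m$. Let $n_\rho$ be the sum of all these $k$ on both sides. Let $\Psi_d$ be $\Psi$ with $v,q_1,q_2$ raised to the $d$th power, extended by zero between different $H_r$.

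\begin{proposition}\label{count}
We have
$$Z(\phi)=q^{\Area\Delta}\prod_\rho\omega_\rho(-1)^{n_\rho}\,\Psi_{d(\rho)}(\gamma_\rho,\gamma'_\rho).$$
\end{proposition}
\begin{proof}
Attach representations $\rho_i$ and $\rho'_j$ periodically to the steps of chains at 0 and $\infty$. Let
$$\mathscr M=\bigoplus_{(V,L,M)}\Hom\Big(\bigotimes_j\rho'_j(\gr^jM),\ \bigotimes_i\rho_i(\gr^iL)\Big)_{\Aut(V,L,M)},$$
where the sum is over isomorphism classes and the tensor products are over one period. Let $c_w$ sum over all $L'$ with $\pos(L',L)=w$, and let $c'_w$ sum over all $M'$ with $\pos(M,M')=w$. In both cases we use the canonical isomorphisms of steps, and divide by $v^{kk'}$ for each inversion between steps of dimensions $k,k'$. These operators compose when lengths add. Let $E$ multiply a summand by $q_1^{h^1}q_2^{h^0}$.

Attach the factors $\sh_k(\rho)$ of $\phi$ to the steps of the two paths. The trace of $c_wc'_{w'}E$ is a sum over isomorphisms $Y:(V,L',M')\to(V,L,M)$, with weight $1/|\Aut(V,L,M)|$. These are the quadruples of Lemma \ref{chains}. The steps belonging to one factor are permuted cyclically by $Y$, with monodromy $Y^ax^{-b}$. This is $\xi_D$ at 0. It is $\xi_D^{-1}$ at $\infty$, where the representations are dualized. The sum over flags produces the induced characters $\phi_D$. By Lemma \ref{path}(i), the normalizing exponents add up to $2\Area\Delta$. So
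$$Z(\phi)=q^{\Area\Delta}\Tr(c_wc'_{w'}E).$$
Now replace each factor $\sh_k(\rho)$ by $k$ consecutive entries of the path labelled by $\rho$, and insert the projectors onto the summands $\sh_k(\rho)$. The trace is unchanged, and all labels are cuspidal.

By the Birkhoff decomposition, $L$ and $M$ are split by a common bigrading of $V$. Each chain induces flags in the steps of the other. The unipotent radical of any one of these flags is induced by automorphisms of the triple which act trivially on the other steps. By cuspidality, a summand of $\mathscr M$ vanishes unless all the flags are trivial. This means that $V=\bigoplus V_i$, where $(V_i)_i$ splits $L$ and $(V_{\tau(1-j)})_j$ splits $M$, for an affine permutation $\tau$. By Schur's lemma, the summand is a line if $\tau$ respects the labels and zero otherwise. Let $[\tau]$ be its canonical generator, divided by the power of $v$ attached to the inversions of $\tau$.

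Suppose $\ell(s_i\tau)<\ell(\tau)$. Then $\Hom(V_i,V_{i+1})$ acts by automorphisms of the triple, trivially on all steps and transitively on the chains $L'$ occurring in $c_{s_i}$. Hence $c_{s_i}[\tau]=[s_i\tau]$. Also $c_\pi[\tau]=[\pi\tau]$.

Let $\tau_\rho$ be the affine permutation induced by $\tau$ on the indices labelled $\rho$, numbered so that the first positive one is 1. Send $[\tau]$ to $\bigotimes_\rho\omega_\rho(-1)^{\ell(\tau_\rho)}\oT_{\tau_\rho}$. This identifies $\mathscr M$ with a tensor product of affine Hecke algebras with parameters $v^{d(\rho)}$, and $E$ has eigenvalues $\prod\wt(\tau_\rho)^{d(\rho)}$. By the preceding paragraph and \eqref{quad}, for $1\le i<r$ the operator $c_{s_i}$ becomes the identity if the two labels differ. If both are $\rho$, it becomes $\omega_\rho(-1)$ times the corresponding generator in the factor $\rho$. The operator $c_\pi$ becomes $\pi$ in the factor of the last label. A reduced word for $w$ induces reduced words for the $w_\rho$, so $c_w$ is left multiplication by $\bigotimes\omega_\rho(-1)^{\ell(w_\rho)}T_{w_\rho}$. In the same way, $c'_{w'}$ is right multiplication by $\bigotimes\omega_\rho(-1)^{\ell(w'_\rho)}T_{w'_\rho}^\vee$.

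The trace thus factors over $\rho$. Since $w_\rho$ and $w'_\rho$ are the permutations of the subpaths labelled $\rho$, Lemma \ref{path}(ii) identifies the factor with $\omega_\rho(-1)^{\ell(w_\rho)+\ell(w'_\rho)}\Psi_{d(\rho)}(\gamma_\rho,\gamma'_\rho)$. It vanishes unless the two subpaths have the same sum. In that case $\ell(w_\rho)+\ell(w'_\rho)$ is twice the area of a polygon of lattice perimeter $n_\rho$, and has the parity of $n_\rho$ by Pick's formula.
\end{proof}

By linearity and Lemma \ref{rational}, every $Z(\phi)$ is a rational function which can be restricted to $q_1q_2=q$. \emph{From now on we make this restriction.}

\section{Formulas in the elliptic Hall algebra}\label{s4}

\subsection{A single slope}
Let $\iota_m$ be the homomorphism from symmetric functions to $\Lambda_m$ with $\iota_m(\pp_j)=\eta_ju_{jm}$.

\begin{proposition}\label{slope}
$\Upsilon(\gamma(k,m))=\iota_m(\sh_k)$.
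\end{proposition}
\begin{proof}
Put $A_k=\Upsilon(\gamma(k,m))$. An ordered monomial of degree $km$ which is not in $\Lambda_m$ begins with a factor of smaller slope than $m$. It is thus a combination of words which violate the inequality of Lemma \ref{support}(ii), so it is orthogonal to $A_k$. By (E2), $A_k\in\Lambda_m$. Write $A(s)=\sum_{k\ge0}A_ks^k=\exp\sum_jB_js^j/j$.

By Theorem \ref{hecke} and Proposition \ref{count}, the pairing of $\prod A_{\nu_i}$ with $\prod A_{\nu'_j}$ counts flagged sheaves on the surface with rays $\pm m$, for every prime power $q$. So it is independent of $m$. For $m=(1,0)$, it is $\Psi$ of two symmetrizers, which is the sum of $\wt$ over the double cosets of the two Young subgroups in $W$. A double coset records how many indices of each block are sent to each translate of each block. By \eqref{eta},
$$\Big(\prod_iA(s_i),\prod_lA(t_l)\Big)=\exp\sum_{j\ge1}\frac{\eta_j^2}{j\kappa_j}\,\pp_j(s)\pp_j(t).$$
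Hence the monomials in the $B_j$ are orthogonal with nonzero norms. Counting dimensions, they form a basis of $\Lambda_m$. So $B_j$ is orthogonal to all decomposable elements of $\Lambda_m$, and is a multiple of $u_{jm}$.

To find the multiple, let $\zeta=-v^{-1}$. The character $\sgn(T_w)=\zeta^{\ell(w)}$ of $H_r$ kills \eqref{R1} and \eqref{R2}, and $\sgn(X_i)=\zeta^{r+1-2i}$. The identity $\psi_\zeta(\Upsilon(h))=\sgn(h)\,\x^{(r,\deg h)}$ holds for $h=X^d$, hence for all homogeneous $h$. As $\sgn(\varepsilon)=0$ for $k>1$, we get $\psi_\zeta(A(s))=1+s\x^m$. Therefore $\psi_\zeta(B_j)=(-1)^{j-1}\x^{jm}=\psi_\zeta(\eta_ju_{jm})$.
\end{proof}

For symmetric functions $f=(f_D)$, define
$$\langle f\rangle=\Big(\prod_m\iota_m(f_{D_m}),\ \prod_m\iota_m(f_{D_{-m}})\Big).$$
The products are over the right rays $m$ and the left rays $-m$, by decreasing slope. Define $\langle f\rangle_d$ in the same way with the parameters $v^d,q_1^d,q_2^d$. Theorem \ref{hecke} and Propositions \ref{count} and \ref{slope} give the count for every boundary condition.

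\begin{theorem}\label{general}
Let $\phi_D=\prod_\rho\phi_{D,\rho}$ with $\phi_{D,\rho}\in\Lambda_\rho$ homogeneous, and let $n_\rho=\sum_D\deg\phi_{D,\rho}$. Then
$$Z(\phi)=q^{\Area\Delta}\prod_\rho\omega_\rho(-1)^{n_\rho}\,\big\langle(\phi_{D,\rho})_D\big\rangle_{d(\rho)}.$$
\end{theorem}

\subsection{Blow-ups}
Blow up distinct points $\xi_D=\alpha_i\in\FF_q^*$ of a divisor $D$. The strict transform of $D$ is not complete, so a complete curve of degree 0 on it is disjoint from it. Let $\chi$ be a local equation of $D$. The complement of the strict transform is affine over $X^o$, and is obtained by adjoining $\chi^{-1}\prod_i(\xi_D-\alpha_i)$. Hence push-forward preserves cohomology, and identifies sheaves on this complement with sheaves on $X^o$ for which $\prod_i(\xi_D-\alpha_i)$ kills $\cF|_D$. The multiplicity $p_i$ of the eigenvalue $\alpha_i$ is the degree on the $i$th exceptional divisor.

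So a blow-up imposes the indicator function $\phi_\bP$ of a semisimple conjugacy class. It is the induction product of the indicator functions of the scalars $\alpha_i\in\GL_{p_i}(\FF_q)$. Expand these in irreducible characters. Formula \eqref{green} and the dual Cauchy identity give
\begin{equation}\label{blow}
\sum_\bP v^{\sum p_i^2}\phi_\bP\,s^\bP=\prod_i\prod_\rho\exp\sum_{j\ge1}\frac{(-1)^{j-1}}j\Big(\frac{s_i^{d}}{\omega_\rho(\alpha_i)}\Big)^j\,\frac{\pp_j(\rho)}{\eta_{dj}},\qquad d=d(\rho).
\end{equation}
In $\langle\ \rangle_d$, the factor indexed by $i,\rho$ becomes $\sT_m(s_i^d/\omega_\rho(\alpha_i))$. The class of the sheaves on the blow-up satisfies $\beta^2=2\Area\Delta-\sum p_i^2$, where the sum is over all blown-up points.

\subsection{Commutator formulas}
Let $m_1,\ldots,m_n$ and $m'_1,\ldots,m'_l$ be paths, and let $k_1,\ldots,k_l$ be positive integers. Take the toric surface with rays $-m_i$ and $m'_j$. Blow up distinct rational points, one on $D_{-m_i}$ for each $i$. Let $Z_{\bf k}[\bP]$ be the weighted count of sheaves of degrees $\bP$ on the exceptional divisors and degree 0 on the strict transforms of the $D_{-m_i}$, flagged along the right rays with a step of dimension $k_j$ for each $m'_j$.

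\begin{theorem}\label{full}
We have
$$\Big(\sT_{m_1}(s_1)\cdots\sT_{m_n}(s_n),\ \iota_{m'_1}(\sh_{k_1})\cdots\iota_{m'_l}(\sh_{k_l})\Big)=\sum_\bP q^{-\beta^2/2}Z_{\bf k}[\bP]\,s^\bP,$$
summed over $\bP$ with $\sum p_im_i=\sum k_jm'_j$. The counts determine $\sT_{m_1}(s_1)\cdots\sT_{m_n}(s_n)$.
\end{theorem}
\begin{proof}
The number of flags is a product of characters $\sh_k(\rho)$ with $\rho$ the trivial character of $\FF_q^*$. No other $\rho$ occurs on the right rays, so no other $\rho$ contributes in Theorem \ref{general}. The formula follows from \eqref{blow}.

The assignment $u_m\mapsto-u_m$, $q_i\mapsto q_i^{-1}$ defines an anti-automorphism of $\cE^+$. So the monomials ordered by decreasing slope also form a basis, and the second arguments of the pairing span $\cE^+$.
\end{proof}

Allowing repeated vectors and specializing the power sums of the $s_i$, we can replace each factor by any element $\exp\sum_kc_ku_{km}$. Thus Theorem \ref{full} covers the commutator of arbitrary generators with independent directions.

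\begin{proof}[Proof of Theorem \ref{main}{\rm(i)}]
Move the first quadrant into the open right half-plane as before. Multiplication by $\sS$ on the left and $\sT$ on the right preserves the ordering of monomials. So $\sF_{(a,b)}$ is also the component of $\sT\sS$ in $\Lambda_m$, where $m$ is the outgoing direction. By Theorem \ref{full}, $(\sF[\bP],\iota_m(\sh_\nu))=v^{-\beta^2}Z_\nu[\bP]$. Multiply by the monomial symmetric function of $\nu$ and sum over $\nu$. By the Cauchy identity and (E2), the left side becomes $\sF[\bP]$ evaluated at $u_{jm}=\eta_j\pp_j/\kappa_j$. Now use \eqref{eta} and the fact that $\sF[\bP]$ has degree $k$.
\end{proof}

\section{Integral curves}\label{s5}

\subsection{Arbitrary directions}
Let $m_1,\ldots,m_n$ be any primitive vectors, in coordinates for which none is vertical. Blow up distinct points $\alpha_i\in\FF_q^*$ of the divisors $D_{m_i}$, and remove the strict transform of the whole boundary. The classes of complete curves in the resulting surface $U$ are indexed by the \emph{balanced} $\bP\in\NN^n$, those with $\sum p_im_i=0$. Let $Z[\bP]$ be the weighted count of sheaves on $U$ of class $\bP$, and let
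$$\wp(\bP)=\prod_i(-\alpha_i)^{p_i}$$
be the period. Comparing the coefficients of an equation at the vertices of its Newton polygon shows that $\wp(\bP)=1$ if a curve of class $\bP$ exists.

Define rational functions $\Omega_\bP$, symmetric in $q_1,q_2,q_3$, by
\begin{equation}\label{omega}
\Big(\prod_{m_i\ \rm right}\sT_{m_i}(s_i),\ \prod_{m_i\ \rm left}\sT_{-m_i}(s_i)\Big)=\exp\sum_{\bP\neq0}\sum_{j\ge1}\frac{\Omega_\bP(q_1^j,q_2^j,q_3^j)}{j\kappa_j}\,s^{j\bP}.
\end{equation}
Both products are ordered by decreasing slope.

\begin{theorem}\label{bps}
For all positions of the points,
$$\sum_\bP q^{-\beta^2/2}Z[\bP]\,s^\bP=\exp\sum_{\bP\ne0,\ \wp(\bP)=1}\ \sum_{j\ge1}\frac{(q^j-1)\,\Omega_\bP(q_1^j,q_2^j,q_3^j)}{j\kappa_j}\,s^{j\bP}.$$
\end{theorem}
\begin{proof}
By Theorem \ref{general} and \eqref{blow}, the left side is a product over $\rho$. The factor of $\rho$ is \eqref{omega} with parameters $q_i^d$ and with $s_i$ replaced by $s_i^d/\omega_\rho(-\alpha_i)$. In the logarithm of the product, the term $\Omega_\bP(q_1^j,q_2^j,q_3^j)s^{j\bP}/(j\kappa_j)$ occurs with coefficient
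$$\sum_{\rho:\ d(\rho)|j}d(\rho)\,\omega_\rho(\wp(\bP))^{-j/d(\rho)}.$$
Cuspidal representations of $\GL_d(\FF_q)$ correspond to Frobenius orbits of size $d$ of characters of $\FF_{q^d}^*$, and $\omega_\rho$ is the restriction to $\FF_q^*$. Composing with the norm, the coefficient is the sum of all characters of $\FF_{q^j}^*$ at $\wp(\bP)^{-1}$. It equals $q^j-1$ if $\wp(\bP)=1$, and 0 otherwise.
\end{proof}

\subsection{Hilbert schemes}
Call the points \emph{generic for $\bP$} if $\wp(\bP)=1$ and $\wp(\bP')\ne1$ for all other nonzero balanced $\bP'$ with $p'_i\le p_i$. All curves of class $\bP$ in $U$ are then geometrically integral, of arithmetic genus $g=\beta^2/2+1$. Generic points exist over $\CC$ for every $\bP\neq0$: if $\bP=j\bP_0$ with $\bP_0$ indivisible, take general points subject to $\wp(\bP_0)=e^{2\pi i/j}$. Let $\mathcal C^{[n]}$ be the relative Hilbert scheme of these curves.

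\begin{theorem}\label{char}
Every $\Omega_\bP$ is a virtual character of $\SL_3$. For points generic for $\bP$,
$$\sum_{n\ge0}|\mathcal C^{[n]}(\FF_q)|\,z^n=\frac{(qz)^g\,\Omega_\bP(z^{-1},qz,q^{-1})}{(1-z)(1-qz)}.$$
Over $\CC$, the same formula gives the Hodge-Deligne polynomials of the $\mathcal C^{[n]}$.
\end{theorem}
\begin{proof}
Each sheaf is torsion-free of rank 1 on its support, with automorphism group $\FF_q^*$. At $q_1=z^{-1}$ and $q_2=qz$, its weight is $z^\chi q^{h^0}$, where $\chi=h^0-h^1$. The number of sheaves with given $\chi$ is periodic in $\chi$. So the sums of $z^\chi$ over the sheaves with $\chi\ge0$ and with $\chi<0$ are opposite rational functions. We may therefore replace $q^{h^0}$ by $q^{h^0}-1$, and $Z[\bP]$ counts sheaves with a nonzero section. On an integral Gorenstein curve, these pairs correspond to subschemes of length $\chi+g-1$ \cite[Appendix B]{PT}. Thus
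\begin{equation}\label{pairs}
Z[\bP]=z^{1-g}\sum_n|\mathcal C^{[n]}(\FF_q)|\,z^n,
\end{equation}
and by Riemann-Roch the sum times $(1-z)(1-qz)$ is a polynomial of degree at most $2g$. Theorem \ref{bps} gives $Z[\bP]=q^{g-1}(q-1)\Omega_\bP/\kappa_1$, and the formula follows from \eqref{eta}.

Spread out generic complex points over a finitely generated ring, so that they remain distinct and generic over every finite field to which the ring maps. Each coefficient of $z^n$ on the right is a rational function of $q$ with integer values at infinitely many integers, hence a polynomial. By Katz's theorem \cite{Ka}, a polynomial which counts the points of all finite field fibers has integer coefficients and equals the Hodge-Deligne polynomial. So $\Omega_\bP\in\ZZ[q_1^{\pm1},q_2^{\pm1}]$. Being symmetric, it is a virtual character.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hilb}]
Every complete curve disjoint from the strict transforms of $D_1,D_2$ meets $D_\out$. For $k=1$, the curves are therefore geometrically integral, and \eqref{pairs} holds for $Z_{(1)}[\bP]$. Theorem \ref{main}(i) reads $c[\bP]=-q^{-g}(1-q_1)(1-q_2)Z_{(1)}[\bP]$, which is the stated formula. Integrality follows as above.
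\end{proof}

\subsection{Examples}
Let $\sigma=q_1+q_2+q_3$ be the standard character of $\SL_3$. First take $(a,b)=(3,2)$ and $\bP=(1+1+1,\,1+1)$. Then $c[\bP]$ is the coefficient of $u_{(3,2)}$ in $u_{(0,1)}^2u_{(1,0)}^3$. After moving $u_{(0,1)}^2$ to the right, only $e_{(2,0,0)}+2e_{(1,1,0)}$ contributes, and \eqref{rel} gives
$$c[\bP]=\frac{\kappa_2}{2\kappa_1}+\frac{\kappa_1}2+2=3+\sigma,\qquad N[\bP]=6.$$
The geometric side can be checked by hand. The curves form a pencil $f_0+\lambda xy$, $\lambda\in\FF_q$, of arithmetic genus 1. Each point of the torus lies on one member, and each member has 6 further points. So $|\mathcal C^{[1]}(\FF_q)|=(q-1)^2+6q$. Theorem \ref{hilb} predicts $q(1+q)+3q+1$, which is the same.

Next take $(a,b)=(1,1)$, $k=3$ and $\bP=(1+1+1,\,1+1+1)$. Writing $\vartheta_j=\vartheta_{(j,j)}$, a similar calculation yields
$$\sF[\bP]=(3+\sigma)\,\vartheta_3+(9+\kappa_1)\,\vartheta_1\vartheta_2+6\,\vartheta_1^3,\qquad c[\bP]=(3+\sigma)\,\frac{\kappa_3}{3\kappa_1}.$$
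At $q_i=1$ we obtain $c[\bP]=3\cdot18$, in agreement with the 18 plane cubics of \cite[Section 6.4]{GPS}.

\end{document}
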